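\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,bm,mathrsfs}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Aff}{\mathbb{A}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Ql}{\mathbb{Q}_\ell}
\newcommand{\cc}{{\bm{c}}}
\newcommand{\LL}{\mathscr{L}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\ol}{\overline}
\newcommand{\mcal}{\mathcal}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\tr}{\operatorname{tr}}
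\newcommand{\Prim}{\operatorname{Prim}}

\begin{document}

\title{Linear structure in the failure of square-root cancellation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $V\subseteq\PP^{m-1}$ be a smooth hypersurface of degree at least $3$ over any finite field.
We prove that the hyperplane sections of $V$ failing square-root cancellation are parametrized by finitely many linear spaces, of codimension at least $m/2$ for even $m$ and at least $(m+3)/2$ for odd $m$.
Both bounds are optimal; the previous general bound, due to Wang, was $2$.
We also find the growth exponents of all moments of these point counts, and list the failures for diagonal forms.
\end{abstract}

\maketitle

\section{Introduction}

Given a projective scheme $X$ over a finite field $\FF_q$, put $E(X)=\#X(\FF_q)-\#\PP^{\dim X}(\FF_q)$.
In the terminology of Wang \cite{Wan23}, $X$ \emph{satisfies square-root cancellation} if
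\begin{equation}\label{eq:sqrt}
E(X_{\FF_{q^r}})\ll_X q^{r(\dim X)/2}\qquad\text{for all }r\geq1,
\end{equation}
and \emph{fails} it otherwise.
Smooth complete intersections satisfy \eqref{eq:sqrt}, by Deligne \cite{Del74}.
Hooley and Katz \cite{Hoo91} showed that isolated singularities cost at most a factor $q^{r/2}$, and Hooley asked how to recognize when \eqref{eq:sqrt} really fails.
We study this question for hyperplane sections of a fixed hypersurface, the family that arises in the circle method.

By the \emph{Main Setup} we mean a finite field $k$, integers $m,d\geq3$, and a form $F\in k[x_1,\dots,x_m]$ of degree $d$ defining a smooth hypersurface $V\subseteq\PP^{m-1}_k$.
For a nonzero vector $\cc$, let $H_\cc$ be the hyperplane $\cc\cdot\bm{x}=0$, and let $V_\cc=V\cap H_\cc$.
For a linear subspace $\Lambda\subseteq\PP^{m-1}$, let $\Lambda^\perp\subseteq\Aff^m$ be the space of those $\cc$ for which $\cc\cdot\bm{x}$ vanishes on $\Lambda$. Its codimension is $1+\dim\Lambda$.

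Deligne's theorem confines the failures to the dual variety of $V$.
When $\operatorname{char}k\nmid d(d-1)$, Wang \cite[Theorem~1.1]{Wan23} used work of Lindner \cite{Lin20} to confine them to the singular locus of the dual variety, which has codimension $2$.
To our knowledge, this has remained the best bound for general $V$.
(See \cite{BKW25} for the related theory of stratifications of exponential sums.)
For cubics with $m\in\{4,6\}$, Wang also characterized the failures by the presence of linear spaces or cubic scrolls \cite[Theorem~1.2]{Wan23}; see \cite{MV23} for a complex counterpart.

Our main result gives the shape of the failure locus and the optimal bound on its size, with no condition on the characteristic.

\begin{theorem}\label{thm:main}
In the Main Setup, there is a set $\LL$ of $O_{d,m}(1)$ proper linear subspaces of $\PP^{m-1}_{\ol k}$ with the following property.
For nonzero $\cc$ over any finite extension of $k$, the section $V_\cc$ fails square-root cancellation if and only if $\cc$ lies in
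\[
B=\bigcup_{\Lambda\in\LL}\Lambda^\perp\subseteq\Aff^m_{\ol k}.
\]
Moreover:
\begin{enumerate}
\item If $m$ is even, then $B$ has codimension $\geq m/2$. Its components of codimension $m/2$ are exactly the spaces $\Pi^\perp$, where $\Pi$ is an $\frac{m-2}{2}$-plane contained in $V_{\ol k}$.
\item If $m$ is odd, then $B$ has codimension $\geq(m+3)/2$.
\item For all $d\geq3$, $m\geq4$ and all primes $p$, the relevant bound is attained by some $V$ over some finite field of characteristic $p$.
\end{enumerate}
\end{theorem}

The hypothesis $d\geq 3$ is needed: for a quadric with $m$ even, every tangent section fails \cite[\S5]{Wan23}.
Part~(1) contains Starr's theorem \cite{Sta06} that $V_{\ol k}$ has finitely many $\frac{m-2}{2}$-planes.

Theorem~\ref{thm:main} comes from a more precise statement, valid for complete intersections.
It says that the whole excess in a point count is carried by one of finitely many fixed linear sections.
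We put $\PP^j=\emptyset$ for $j<0$.

\begin{theorem}\label{thm:ci}
Let $k$ be a finite field.
Let $V\subseteq\PP^{m-1}_k$ be a smooth complete intersection of dimension $n=m-1-s\geq1$, defined by $s\geq 1$ forms of degrees $d_1,\dots,d_s\geq3$.
There is a set $\LL$ of $O(1)$ proper linear subspaces of $\PP^{m-1}_{\ol k}$ such that the following hold for every finite extension $\FF_q/k$ and every nonzero $\cc\in\FF_q^m$.
\begin{enumerate}
\item If $H_\cc$ contains no member of $\LL$, then $V_\cc$ satisfies square-root cancellation, and $E(V_\cc)=O(q^{(n-1)/2})$.
\item Otherwise $V_\cc$ fails square-root cancellation, and $E(V_\cc)=O(q^{n/2})$. In this case $H_\cc$ contains a largest member $\Lambda_\cc$ of $\LL$, which is defined over $\FF_q$, and
\[
E(V_\cc)=\#(V\cap\Lambda_\cc)(\FF_q)-\#\PP^{\dim\Lambda_\cc-s}(\FF_q)+O(q^{(n-1)/2}).
\]
\item If $n$ is odd, every member of $\LL$ has dimension $\geq s+(n+1)/2$. If $n$ is even, every member has dimension $\geq n/2$, and the members of dimension $n/2$ are exactly the $\frac n2$-planes contained in $V_{\ol k}$.
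\end{enumerate}
The implied constants depend only on $m,d_1,\dots,d_s$.
\end{theorem}

To prove this, we attach to each linear subspace $\Lambda$ the space $D(\Lambda)$ of primitive middle cohomology classes of $V$ supported on $V\cap\Lambda$.
Failure for $V_\cc$ amounts to $D(H_\cc)\neq0$.
The main point is the identity
\[
D(\Lambda_1)\cap D(\Lambda_2)=D(\Lambda_1\cap\Lambda_2).
\]
It holds because $\Lambda_1\cup\Lambda_2$ is cut out by quadrics, whose degree is smaller than each $d_j$, and a Lefschetz theorem holds on the complement of any such set (Proposition~\ref{prop:lefschetz}).
Over $\CC$, Dimca \cite{Dim05} earlier proved a closely related connectivity theorem for the complement of a hypersurface of smaller degree.
Our argument, valid in every characteristic, moves $V$ in a family with fixed base locus; such families were studied by Otwinowska and Saito \cite{OS05}.
Primitive classes detected by singular hyperplane sections also appear in the work of Thomas and Green--Griffiths on the Hodge conjecture; see \cite{dCM07,Sai08}.

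Two things are not achieved.
Our bound on $\#\LL$ is not explicit, and for general $V$ we do not classify the members of $\LL$ of dimension above $n/2$.
In particular, of the hyperplanes that themselves belong to $\LL$, we show only that their number is bounded.
For diagonal forms, however, we can list all failures.
The next result extends \cite[Theorem~1.3]{Wan23}, which treats $d=3$ and $m\in\{4,6\}$ in sufficiently large characteristic.

\begin{theorem}\label{thm:diag}
In the Main Setup, let $F=F_1x_1^d+\dots+F_mx_m^d$, and suppose $\operatorname{char}k>2d-1$.
Let $\cc\in k^m\setminus\{\bm0\}$, and put $\nu(\lambda)=\#\{i:c_i^d/F_i=\lambda\}$.
Then $V_\cc$ fails square-root cancellation if and only if both of the following hold:
\begin{enumerate}
\item for every $\lambda\in k^\times$, we have $2\mid\nu(\lambda)$ if $d$ is odd, and $\nu(\lambda)\equiv\nu(-\lambda)\bmod(d-1)$ if $d$ is even;
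\item $m$ is even or $\nu(0)\geq2$.
\end{enumerate}
\end{theorem}

Wang \cite[Question~6.1]{Wan23} asked for the best bound on the dimension of the set of hyperplane sections of a smooth complex cubic fourfold that contain a singular cubic scroll.
This set can be nonempty \cite[Remark~6.2]{Wan23}, so the following theorem shows that the answer is $0$.

\begin{theorem}\label{thm:scroll}
Let $V\subseteq\PP^5_\CC$ be a smooth cubic hypersurface.
Only finitely many hyperplane sections of $V$ contain a cubic scroll, smooth or singular.
\end{theorem}

Finally we turn to moments.
Let $G\in\ZZ[x_1,\dots,x_m]$ be a form of degree $d$, with $m,d\geq3$, defining a hypersurface $V$ that is smooth over $\CC$.
For $q=p^r$ and $\cc\in\FF_q^m$, let $E_\cc(q)=\#V_\cc(\FF_q)-\#\PP^{m-3}(\FF_q)$.
Problem~1.5 of \cite{Wan23} asks for estimates of $e_G(\sigma)$, where
\[
M_G(q,\sigma)=\sum_{\cc\in\FF_q^m\setminus\{\bm0\}}\left|\frac{E_\cc(q)}{q^{(m-3)/2}}\right|^\sigma,
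\qquad
e_G(\sigma)=\limsup_{p\to\infty}\,\sup_{r\geq1}\,\log_q(1+M_G(q,\sigma)).
\]
Wang proved $e_G(4)\leq m$, and $e_G(6)\leq6$ for diagonal cubics in six variables.
He expected diagonality to be unnecessary, and asked about asymptotics.
Let $b(G)$ be the dimension of
\[
\{\cc\in\CC^m\setminus\{\bm0\}:\dim H^{m-2}(V_\cc(\CC),\QQ)>\dim H^{m-2}(\PP^{m-3}(\CC),\QQ)\},
\]
with $b(G)=-\infty$ if this set is empty.

\begin{theorem}\label{thm:moments}
Let $G$ be as above.
\begin{enumerate}
\item For every $\sigma>0$ we have $e_G(\sigma)=\max(m,\,b(G)+\sigma/2)$.
In particular, $e_G(\sigma)=m$ for $\sigma\leq m$ if $m$ is even, and for $\sigma\leq m+3$ if $m$ is odd.
\item Let $m$ be even, and let $N_G(q)$ be the number of $\frac{m-2}{2}$-planes in $V_{\FF_q}$ defined over $\FF_q$.
If $p$ is large in terms of $G$, then
\[
M_G(q,m)=(\kappa+N_G(q))\,q^m+O_G(q^{m-1/2}),
\]
where $\kappa=1\cdot3\cdots(m-1)$, except that $\kappa=2$ if $(d,m)=(3,4)$.
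\end{enumerate}
\end{theorem}

After the preliminaries in \S\ref{sec:background}, we develop the geometry in \S\ref{sec:linearity} and deduce Theorems~\ref{thm:main} and~\ref{thm:ci} in \S\ref{sec:counts}.
Theorems~\ref{thm:diag}, \ref{thm:scroll} and~\ref{thm:moments} are proved in \S\ref{sec:diag}, \S\ref{sec:scroll} and Appendix~\ref{sec:moments}, respectively.

\section{General background}\label{sec:background}

We take $\ell=3$ in characteristic $2$, and $\ell=2$ otherwise.
We write $H^i(X)$ for \'etale cohomology with $\Ql$-coefficients over an algebraic closure of the base field, and $\Fr_q$ for geometric Frobenius.
We fix an embedding $\ol{\QQ}_\ell\to\CC$.
Linear subspaces are allowed to be empty.

If $X$ is projective over $\FF_q$, the eigenvalues of $\Fr_q$ on $H^i(X)$ have absolute value at most $q^{i/2}$, with equality if $X$ is smooth \cite{Del74,Del80}.
The sum of the Betti numbers of $X$ is bounded in terms of the ambient dimension and the number and degrees of the defining equations \cite{Kat01}.
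To rule out accidental cancellation among eigenvalues we use, as in \cite[\S2]{Wan23}, the following consequence of Dirichlet's approximation theorem.

\begin{lemma}\label{lem:dirichlet}
If $\alpha_1,\dots,\alpha_t\in\CC$ all have absolute value $\rho>0$, then there are infinitely many $r\geq1$ such that $\Re(\alpha_i^r)\geq\rho^r/2$ for every $i$.
\end{lemma}

We also need Deligne's Lefschetz theorem for general hyperplanes; see \cite[Appendix]{Kat93}.
We recall the proof, since it matters to us that neither properness nor a condition on the characteristic is required.

\begin{lemma}[Deligne]\label{lem:deligne}
Let $W$ be a smooth locally closed subscheme of $\PP^M$, of pure dimension $w\geq1$, over an algebraically closed field.
For a general hyperplane $H$, the map $H^i(W)\to H^i(W\cap H)$ is bijective for $i<w-1$ and injective for $i=w-1$.
\end{lemma}

\begin{proof}
Let $u\colon W\to\PP^M$ be the inclusion, and let $\mcal F=Ru_*\Ql$.
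The universal hyperplane is smooth over $\PP^M$.
Apply smooth base change along this projection, and then generic base change \cite[Th.~finitude, 1.9]{Del77} over the dual projective space.
This shows that for general $H$, the complex $\mcal F|_H$ is the direct image of $\Ql$ from $W\cap H$.
So the map in question is $H^i(\PP^M,\mcal F)\to H^i(H,\mcal F|_H)$, and it suffices to show that $H^i_c(\PP^M\setminus H,\mcal F)=0$ for $i<w$.
This group is dual to $H^{2w-i}(\PP^M\setminus H,u_!\Ql)(w)$.
The latter vanishes by Artin's theorem, since $\PP^M\setminus H$ is affine and $u_!\Ql$ is a sheaf with support of dimension at most $w$.
\end{proof}

\section{Establishing linearity in general}\label{sec:linearity}

In this section $K$ is any algebraically closed field, and $\PP=\PP^{m-1}_K$.
We let $V\subseteq\PP$ be a smooth complete intersection of dimension $n=m-1-s\geq1$, defined by forms $F_1,\dots,F_s$ of degrees $d_1,\dots,d_s\geq3$.
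Such a $V$ is irreducible and lies in no hyperplane, so $\dim V_\cc=n-1$.
Let $\JJ$ be the extension by zero of $\Ql$ from $\PP\setminus V$ to $\PP$, so that
\begin{equation}\label{eq:J}
0\to\JJ\to\Ql\to(\Ql)_V\to0
\end{equation}
is exact.

\begin{proposition}\label{prop:lefschetz}
Let $Z\subseteq\PP$ be the common zero set of a collection of forms, each of degree less than $\min_jd_j$.
Let $U=\PP\setminus Z$.
Then $H^i(U)\to H^i(U\cap V)$ is bijective for $i<n$ and injective for $i=n$.
Equivalently, $H^i(U,\JJ)=0$ for $i\leq n$.
\end{proposition}

\begin{proof}
The equivalence follows from \eqref{eq:J}.
We may assume $U\neq\emptyset$.
Let $I$ be the ideal generated by the given forms, and let $A$ be the affine space $I_{d_1}\times\dots\times I_{d_s}$.
For $\bm g\in A$, define $V^{\bm g}$ by
\[
F_1+g_1=\dots=F_s+g_s=0.
\]
The set $V^{\bm g}\cap Z$ does not depend on $\bm g$; call it $Y$.
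Let $A^\circ\subseteq A$ be the open set on which $V^{\bm g}$ is smooth of dimension $n$.
It is connected and contains $\bm0$.

\emph{Step 1: if the conclusion holds for $V^{\bm g}$ for one $\bm g\in A^\circ$, then it holds for $V$.}
The family $\mcal V\to A^\circ$ of the $V^{\bm g}$ is smooth and proper, and contains $Y\times A^\circ$ as a closed subset.
The complement $\pi\colon\mcal W\to A^\circ$ has fibers $U\cap V^{\bm g}$.
The long exact sequence with compact supports places $R^i\pi_!\Ql$ among the lisse cohomology sheaves of $\mcal V\to A^\circ$ and the constant sheaves $H^*(Y)$.
Hence every $R^i\pi_!\Ql$ is lisse.

As $\pi$ is smooth, relative Poincar\'e duality now identifies $R^i\pi_*\Ql$ with the dual of $R^{2n-i}\pi_!\Ql(n)$.
So $R^i\pi_*\Ql$ is lisse, with stalks $H^i(U\cap V^{\bm g})$.
Pullback along $\mcal W\to U$ gives a morphism from the constant sheaf $H^i(U)$ to $R^i\pi_*\Ql$, whose stalks are the restriction maps.
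Its kernel and cokernel have constant rank, because $A^\circ$ is connected.

\emph{Step 2: the conclusion holds for some $\bm g\in A^\circ$.}
Let $Q$ be one of the forms defining $Z$, of degree $e$.
Since $e<d_j$, the space $I_{d_j}$ contains $Qx_a^{d_j-e-1}x_b$ for all $a,b$.
On the open set $Qx_a\neq0$, the ratios of these forms to $Qx_a^{d_j-e}$ are the affine coordinates $x_b/x_a$.
Such open sets cover $U$.
So the linear system $KF_j+I_{d_j}$ defines an immersion of $U$ into a projective space.
A general hyperplane section for this immersion has equation $F_j+g_j=0$ with $g_j\in I_{d_j}$ general.

Put $W_0=U$ and $W_j=W_{j-1}\cap\{F_j+g_j=0\}$, choosing $g_1,\dots,g_s$ in turn to be general.
By Bertini's theorem, $W_j$ is smooth of pure dimension $m-1-j$.
By Lemma~\ref{lem:deligne}, the map $H^i(W_{j-1})\to H^i(W_j)$ is bijective for $i<m-1-j$ and injective for $i=m-1-j$.
Composing these maps gives the conclusion for $W_s=U\cap V^{\bm g}$.
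At each stage $g_j$ is free to vary in a dense open set.
So the tuples $\bm g$ obtained are dense in $A$, and one of them lies in $A^\circ$.
\end{proof}

Since $n+1\leq2n$, the map $H^{n+1}(\PP)\to H^{n+1}(V)$ is injective.
So \eqref{eq:J} gives
\[
\Prim(V):=\operatorname{coker}\bigl(H^n(\PP)\to H^n(V)\bigr)=H^{n+1}(\PP,\JJ).
\]

\begin{definition}
The \emph{defect space} of a linear subspace $\Lambda\subseteq\PP$ is
\[
D(\Lambda)=\ker\bigl(H^{n+1}(\PP,\JJ)\to H^{n+1}(\PP\setminus\Lambda,\JJ)\bigr)\subseteq\Prim(V).
\]
\end{definition}

Clearly $D(\emptyset)=0$, and $D(\Lambda)\subseteq D(\Lambda')$ whenever $\Lambda\subseteq\Lambda'$.

\begin{proposition}\label{prop:meet}
For all linear subspaces $\Lambda_1,\Lambda_2\subseteq\PP$ we have $D(\Lambda_1)\cap D(\Lambda_2)=D(\Lambda_1\cap\Lambda_2)$.
\end{proposition}

\begin{proof}
Let $U_j=\PP\setminus\Lambda_j$.
The set $\Lambda_1\cup\Lambda_2$ is cut out by products of two linear forms, and $2<\min_j d_j$.
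So $H^n(U_1\cap U_2,\JJ)=0$ by Proposition~\ref{prop:lefschetz}.
By the Mayer--Vietoris sequence,
\[
H^{n+1}(U_1\cup U_2,\JJ)\to H^{n+1}(U_1,\JJ)\oplus H^{n+1}(U_2,\JJ)
\]
is injective.
Since $U_1\cup U_2=\PP\setminus(\Lambda_1\cap\Lambda_2)$, the claim follows.
\end{proof}

The defect space governs the upper cohomology of every linear section of $V$, proper or not.

\begin{proposition}\label{prop:sections}
Let $\Lambda\subseteq\PP$ be a linear subspace of dimension $\delta$, and let $Y=V\cap\Lambda$.
\begin{enumerate}
\item $H^a(Y)\cong H^a(\PP^{\delta-s})$ for $a>n$.
\item There is an exact sequence $0\to D(\Lambda)^\vee(-n)\to H^n(Y)\to H^n(\PP^{\delta-s})\to0$.
\item $D(\Lambda)$ is the image of $H^n_Y(V)$ in $\Prim(V)$.
\end{enumerate}
If $V$ and $\Lambda$ are defined over a finite field, the maps in \textup{(1)} and \textup{(2)} commute with Frobenius.
\end{proposition}

\begin{proof}
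Apply Proposition~\ref{prop:lefschetz} with $Z=\emptyset$ and with $Z=\Lambda$.
The long exact sequence for cohomology with supports then gives
\[
H^i_\Lambda(\PP,\JJ)=0\quad(i\leq n),\qquad H^{n+1}_\Lambda(\PP,\JJ)=D(\Lambda).
\]
So \eqref{eq:J} yields $H^i_\Lambda(\PP)\cong H^i_Y(V)$ for $i<n$, and an exact sequence
\[
0\to H^n_\Lambda(\PP)\to H^n_Y(V)\to D(\Lambda)\to H^{n+1}_\Lambda(\PP)\to H^{n+1}_Y(V).
\]
The last arrow is injective, because both maps in $H^{n+1}_\Lambda(\PP)\to H^{n+1}(\PP)\to H^{n+1}(V)$ are injective.
Thus $H^n_Y(V)\to D(\Lambda)$ is onto, which proves (3).
For $a\geq0$, Poincar\'e duality on $V$ and on $\PP$ gives
\[
H^{2n-a}_Y(V)^\vee(-n)\cong H^a(Y),\qquad
H^{2n-a}_\Lambda(\PP)^\vee(-n)\cong H^{a+2s}(\Lambda)(s)\cong H^a(\PP^{\delta-s}).
\]
Dualizing therefore proves (1) and (2).
\end{proof}

\begin{lemma}\label{lem:finite}
As $\cc$ varies in $K^m\setminus\{\bm0\}$, the subspace $D(H_\cc)\subseteq\Prim(V)$ takes finitely many values.
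Their number is bounded in terms of $m,d_1,\dots,d_s$.
\end{lemma}

\begin{proof}
Let $N_\cc$ be the kernel of $H^n(V)\to H^n(V_\cc)$.
By Poincar\'e duality, the image of $H^n_{V_\cc}(V)\to H^n(V)$ is the annihilator of $N_\cc$.
So $N_\cc$ determines $D(H_\cc)$, by Proposition~\ref{prop:sections}(3).

Let $S$ be the scheme over $\ZZ[1/\ell]$ parametrizing tuples $(F_1,\dots,F_s)$ that define a smooth complete intersection.
Let $T=S\times(\Aff^m\setminus\{\bm0\})$.
By proper base change, the spaces $N_\cc$ are the stalks of a constructible sheaf $\mcal N$ on $T$.
Partition $T$ into finitely many locally closed subschemes $T_j$ on which $\mcal N$ is lisse.

On a connected component of a geometric fiber of $T_j\to S$, the sheaf $\mcal N$ is a lisse subsheaf of the constant sheaf $H^n(V)$.
So $N_\cc$ is a fixed subspace of $H^n(V)$ on that component.
The number of connected components of the geometric fibers of $T_j\to S$ is bounded \cite[9.7.9]{EGA}.
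Our convention involves only two primes $\ell$, so the bound is independent of the characteristic.
\end{proof}

For nonzero $\cc$, define $\Lambda_\cc$ to be the intersection of all linear subspaces $\Lambda$ with $D(\Lambda)\supseteq D(H_\cc)$.
Put
\[
\LL=\{\Lambda_\cc:D(H_\cc)\neq0\}.
\]

\begin{theorem}\label{thm:geometric}
The size of $\LL$ is bounded in terms of $m,d_1,\dots,d_s$, and the following hold.
\begin{enumerate}
\item $\Lambda_\cc\subseteq H_\cc$ and $D(\Lambda_\cc)=D(H_\cc)$.
\item $D(H_\cc)\neq0$ if and only if $H_\cc$ contains a member of $\LL$. In that case $\Lambda_\cc$ is the largest such member.
\item If $n$ is odd, the members of $\LL$ have dimension $\geq s+(n+1)/2$. If $n$ is even, they have dimension $\geq n/2$, and those of dimension $n/2$ are exactly the $\frac n2$-planes in $V$.
\end{enumerate}
\end{theorem}

\begin{proof}
The space $\Lambda_\cc$ depends only on $D(H_\cc)$, so Lemma~\ref{lem:finite} bounds $\#\LL$.

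(1) The intersection defining $\Lambda_\cc$ includes $H_\cc$, and it equals a finite subintersection.
Now apply Proposition~\ref{prop:meet}.

(2) One direction follows from (1).
Conversely, suppose $H_\cc\supseteq\Lambda_{\cc'}$ with $D(H_{\cc'})\neq0$.
Then $D(\Lambda_\cc)=D(H_\cc)\supseteq D(\Lambda_{\cc'})=D(H_{\cc'})\neq0$.
By the definition of $\Lambda_{\cc'}$, it also follows that $\Lambda_\cc\supseteq\Lambda_{\cc'}$.

(3) Let $\Lambda\in\LL$ have dimension $\delta$, and put $Y=V\cap\Lambda$ and $w=\dim Y$.
Since $D(\Lambda)\neq0$, Proposition~\ref{prop:sections}(2) gives $H^n(Y)\neq0$.
So $w\geq n/2$.
If $n$ is odd, then $2w>n$, so $H^{2w}(\PP^{\delta-s})\cong H^{2w}(Y)\neq0$ by Proposition~\ref{prop:sections}(1).
Hence $\delta\geq s+w\geq s+(n+1)/2$.
If $n$ is even, then $\delta\geq w\geq n/2$, and $\delta=n/2$ forces $\Lambda\subseteq V$.

Conversely, let $\Pi\subseteq V$ be an $\frac n2$-plane.
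Proposition~\ref{prop:sections}(2) gives $\dim D(\Pi)=1$.
So by (2), the vector space $\Pi^\perp$ is covered by the finitely many subspaces $\Lambda^\perp$ with $\Lambda\in\LL$.
As $K$ is infinite, $\Pi^\perp\subseteq\Lambda^\perp$ for one of them.
Then $\Lambda\subseteq\Pi$, and $\Lambda=\Pi$ for dimension reasons.
\end{proof}

\section{Establishing optimal bounds over finite fields}\label{sec:counts}

Let $V/k$ be as in Theorem~\ref{thm:ci}, and apply \S\ref{sec:linearity} with $K=\ol k$.
Let $\Lambda$ be a linear subspace defined over a finite extension $\FF_q$ of $k$.
We compare the trace formulas for $V\cap\Lambda$ and $\PP^{\dim\Lambda-s}$.
Proposition~\ref{prop:sections} handles the degrees $\geq n$, and the bounds of Deligne and Katz from \S\ref{sec:background} handle the degrees $\leq n-1$.
The result is
\begin{equation}\label{eq:count}
\#(V\cap\Lambda)(\FF_q)-\#\PP^{\dim\Lambda-s}(\FF_q)
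=(-1)^n\tr\bigl(\Fr_q\mid D(\Lambda)^\vee(-n)\bigr)+O(q^{(n-1)/2}),
\end{equation}
with a constant depending only on $m,d_1,\dots,d_s$.
Since $D(\Lambda)$ is a subquotient of $H^n(V)$, all eigenvalues in this trace have absolute value $q^{n/2}$.

\begin{proof}[Proof of Theorem~\ref{thm:ci}]
Take $\LL$ as in Theorem~\ref{thm:geometric}, which gives (3).
For $\Lambda=H_\cc$, the left side of \eqref{eq:count} is $E(V_\cc)$.
If $H_\cc$ contains no member of $\LL$, then $D(H_\cc)=0$, and (1) follows.

Otherwise $D(H_\cc)\neq0$.
By \eqref{eq:count} we have $E(V_\cc)=O(q^{n/2})$.
By Lemma~\ref{lem:dirichlet}, the error term over $\FF_{q^r}$ has size $\gg q^{rn/2}$ for infinitely many $r$.
So square-root cancellation fails.
The construction of $\Lambda_\cc$ is Galois-equivariant, so $\Lambda_\cc$ is defined over $\FF_q$.
Finally, $D(\Lambda_\cc)=D(H_\cc)$, so comparing \eqref{eq:count} for these two subspaces gives the formula in (2).
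\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Everything except (3) is the case $s=1$, $n=m-2$ of Theorem~\ref{thm:ci}.
For (3), we work over $\ol{\FF}_p$; any example is then defined over some finite field.

Suppose $m=2t+3$ with $t\geq1$, and name the coordinates $x_1,\dots,x_t,y_1,\dots,y_t,z_1,z_2,z_3$.
Let $f(\bm z)$ define a smooth plane curve $C$ of degree $d$, and put
\[
F=f(\bm z)+y_1g_1+\dots+y_tg_t,\qquad\Lambda=\{y_1=\dots=y_t=0\},
\]
where the $g_i$ are general forms of degree $d-1$.
Away from $\Lambda$, the hypersurface $V$ is smooth by Bertini's theorem, as in Step~2 of Proposition~\ref{prop:lefschetz}.
A singular point on $\Lambda$ would satisfy $\bm z=\bm0$ and $g_1=\dots=g_t=0$.
There is no such point, since $t$ general forms have no common zero on $\PP^{t-1}$.

Now $V\cap\Lambda$ is a $t$-fold cone over $C$, so the left side of \eqref{eq:count} equals $q^tE(C_{\FF_q})$.
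Here $(n-1)/2=t$, and $E(C_{\FF_q})$ is unbounded because $C$ has positive genus.
Hence $D(\Lambda)\neq0$.
So $B$ contains $\Lambda^\perp$, which has codimension $t+3=(m+3)/2$.

If $m=2t$, omit $\bm z$ and $f$.
The same argument shows that $V$ is smooth, and $V$ contains the $\frac{m-2}{2}$-plane $\Lambda$.
\end{proof}

\begin{corollary}\label{cor:count}
In the Main Setup, let $m$ be even and let $\FF_q/k$ be finite.
Only $O_{d,m}(q^{m/2-1})$ nonzero vectors $\cc\in\FF_q^m$ have $\dim\Lambda_\cc>\frac{m-2}2$.
Each $\frac{m-2}2$-plane in $V$ defined over $\FF_q$ equals $\Lambda_\cc$ for $q^{m/2}+O_{d,m}(q^{m/2-1})$ vectors $\cc\in\FF_q^m$.
\end{corollary}

\begin{proof}
A subspace of $\ol k^m$ of dimension $e$ contains at most $q^e$ points of $\FF_q^m$, and $\cc\in\Lambda_\cc^\perp$.
This gives the first claim.
If $\Pi\subseteq V$ is an $\frac{m-2}2$-plane and $\bm 0\neq\cc\in\Pi^\perp$, then $\Lambda_\cc\supseteq\Pi$.
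So the second claim follows from the first.
\end{proof}

\begin{remark}
For $m=5$, only finitely many hyperplane sections fail.
For $m=6$ and a $3$-plane $\Lambda$, Proposition~\ref{prop:sections}(2) shows that $D(\Lambda)\neq0$ exactly when the surface $V\cap\Lambda$ is reducible.
So for $m=6$ and every $d\geq3$, with finitely many exceptional hyperplanes, $V_\cc$ fails if and only if $H_\cc$ contains a plane lying in $V$ or a $3$-plane meeting $V$ in a reducible surface.
\end{remark}

\section{Analysis of diagonal hypersurfaces}\label{sec:diag}

We prove Theorem~\ref{thm:diag} by Katz's method for sums of products of trace functions; see \cite{FKM15} for an exposition.
Here sheaves have $\ol{\QQ}_\ell$-coefficients, and all isomorphisms and monodromy groups are geometric.
Let $p=\operatorname{char}k>2d-1$, and fix a nontrivial additive character $\psi$ of $\FF_p$, extended to finite fields by the trace.
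Let $\Gamma$ be $\mathrm{Sp}_{d-1}$ for odd $d$ and $\mathrm{SL}_{d-1}$ for even $d$, in its standard representation.
We use two results of Katz.
\begin{enumerate}
\item[(K1)] The Fourier transform of $\mcal L_{\psi(y^d)}$ is lisse of rank $d-1$ on $\Aff^1$, with monodromy group $\Gamma$ \cite[Theorems~17 and~19]{Kat87}.
\item[(K2)] Let $\mcal S_1,\dots,\mcal S_j$ be lisse sheaves on a smooth connected curve, each with monodromy group $\Gamma$. Suppose that for $i\neq i'$, neither $\mcal S_{i'}$ nor its dual is a rank-one twist of $\mcal S_i$. Then $\bigoplus_i\mcal S_i$ has monodromy group $\Gamma^j$. This is the Goursat--Kolchin--Ribet criterion \cite[\S1.8]{Kat90}.
\end{enumerate}

For $a\in k$, let $\mcal T_a$ be the sheaf on $\GG_m$ with stalk $H^1_c(\Aff^1_{\ol k},\mcal L_{\psi(x^d/t+ax)})$ at $t$.
It is lisse of rank $d-1$ and pure of weight $1$ \cite[\S3.7]{Del80}.
Let $\mcal E$ be the quadratic Kummer sheaf if $d$ is even, and the constant sheaf if $d$ is odd.
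Put $\mcal S_a=\mcal T_a\otimes\mcal E$.

\begin{lemma}\label{lem:airy}
The sheaf $\mcal T_0$ is the sum of the $d-1$ nontrivial Kummer sheaves of order dividing $d$.
For $a,a'\neq0$, the following hold.
\begin{enumerate}
\item If $a'^d=a^d$, then $\mcal S_{a'}\cong\mcal S_a$. If $a'^d=(-1)^{d+1}a^d$, then $\mcal S_{a'}\cong\mcal S_a^\vee$.
\item $\mcal S_a$ has monodromy group $\Gamma$.
\item If $\mcal S_{a'}$ is a rank-one twist of $\mcal S_a$, then $a'^d=a^d$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $t=u^d$ and $x=uy$.
The pullback of $\mcal T_a$ to the $u$-line extends to the lisse sheaf $\mcal A_a$ on $\Aff^1$ with stalks $H^1_c(\Aff^1_{\ol k},\mcal L_{\psi(y^d+auy)})$.
The covering group $\mu_d$ acts by $(u,y)\mapsto(\zeta u,\zeta^{-1}y)$.
On the stalk at $u=0$ it acts by the sum of its nontrivial characters, each with multiplicity one.
This describes the local monodromy of $\mcal T_a$ at $0$.
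It also describes $\mcal T_0$, since $\mcal A_0$ is constant.

(1) The first claim follows from the substitution $x\mapsto\zeta x$ with $\zeta^d=1$.
The dual of $\mcal T_a$ is obtained by negating the phase, and the substitution $x\mapsto\eta x$ with $\eta^d=-1$ turns it into $\mcal T_{-\eta a}$.

(2) By (K1), $\mcal A_a$ has monodromy group $\Gamma$.
The cover $t=u^d$ is totally ramified at $0$.
So the monodromy group of $\mcal S_a$ is generated by $\Gamma$ and a generator $\gamma$ of the local monodromy at $0$.
If $d$ is even, then $\det\gamma=(-1)^{d-1}\prod_{\zeta\in\mu_d\setminus\{1\}}\zeta=1$.
If $d$ is odd, then $\mcal S_a$ is self-dual by (1), so $\gamma$ preserves the $\Gamma$-invariant bilinear form, which is unique up to scaling.
In both cases $\gamma\in\Gamma$.

(3) Pulling back, we get $\mcal A_{a'}\cong\mcal A_a\otimes\mcal L$ on $\GG_m$ with $\mcal L$ of rank one.
Then $\mcal L$ is unramified at $0$, and taking determinants shows that $\mcal L^{\otimes(d-1)}$ is trivial.
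As $p\nmid d-1$, the sheaf $\mcal L$ is tame on $\Aff^1$, hence trivial.
Fourier inversion now gives $\mcal L_{\psi(y^d/a'^d)}\cong\mcal L_{\psi(y^d/a^d)}$, so $a'^d=a^d$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:diag}]
By Theorem~\ref{thm:ci}, failure is unaffected by finite extensions of $k$.
So we may rescale the variables to make every $F_i=1$; this preserves the numbers $c_i^d/F_i$.
Detecting the two equations of $V_\cc$ by additive characters and using homogeneity, we obtain, over each finite extension $\FF_q/k$,
\[
q^2E(V_\cc)=qE(V)+\sum_{t\in\FF_q^\times}\prod_{i=1}^m\sum_{x\in\FF_q}\psi(x^d/t+c_ix).
\]
Let $\mcal T=\bigotimes_i\mcal T_{c_i}$, which is pure of weight $m$.
Since $E(V)\ll q^{(m-2)/2}$, the trace formula and \cite{Del80} give
\[
E(V_\cc)=(-1)^mq^{-2}\tr\bigl(\Fr_q\mid H^2_c(\GG_{m,\ol k},\mcal T)\bigr)+O(q^{(m-3)/2}).
\]
The group $H^2_c$ is pure of weight $m+2$.
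By Lemma~\ref{lem:dirichlet}, $V_\cc$ fails if and only if this group is nonzero.
As $\mcal T$ is geometrically semisimple, this means that $\mcal T$ has nonzero monodromy invariants.

Write $\mcal T=\mcal T'\otimes\mcal T''$, where
\[
\mcal T'=\bigotimes_{c_i\neq0}\mcal S_{c_i},\qquad\mcal T''=\mcal E^{\otimes(m-\nu(0))}\otimes\mcal T_0^{\otimes\nu(0)}.
\]
By Lemma~\ref{lem:airy} and (K2), monodromy acts on $\mcal T'$ through a full product of copies of $\Gamma$.
There is one copy for each nonzero value $\lambda$ of the $c_i^d$, taken up to sign if $d$ is even.
This product is connected, while monodromy acts on $\mcal T''$ through the finite group $\mu_d$.
So $\mcal T$ has nonzero invariants if and only if both $\mcal T'$ and $\mcal T''$ do.

Let $R$ be the standard representation of $\Gamma$.
For odd $d$, the representation $R^{\otimes\nu}$ has invariants exactly when $\nu$ is even.
For even $d$, the representation $R^{\otimes\nu}\otimes(R^\vee)^{\otimes\nu'}$ has invariants exactly when $\nu\equiv\nu'\bmod(d-1)$.
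So $\mcal T'$ has invariants exactly when condition~(1) holds.

The characters of $\mu_d$ occurring in $\mcal T_0^{\otimes\nu}$ are the trivial one if $\nu=0$, the nontrivial ones if $\nu=1$, and all of them if $\nu\geq2$.
For even $d$, it follows that $\mcal T''$ has invariants exactly when condition~(2) holds.
For odd $d$, it has invariants exactly when $\nu(0)\neq1$.
Given condition~(1), which for odd $d$ forces $\nu(0)\equiv m\bmod2$, this is again equivalent to condition~(2).
\end{proof}

\section{Analysis of cubic fourfolds}\label{sec:scroll}

A \emph{cubic scroll} is here an integral surface of degree $3$ spanning a $4$-plane.
In that $4$-plane, its ideal is generated by the maximal minors $M_1,M_2,M_3$ of a $2\times3$ matrix of linear forms \cite{EH87}.
Let $V=\{F=0\}\subseteq\PP^5_\CC$ be a smooth cubic, with hyperplane class $h$.
On $V$, a plane has self-intersection $3$ and a smooth cubic scroll has self-intersection $7$ \cite[\S4.1]{Has00}.

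A singular cubic scroll $T\subseteq V$ also has $T^2=7$.
To see this, write $F=\sum_iL_iM_i+x_6Q$, where $x_6=0$ is the span of $T$.
Perturb the matrix, keeping $L_i$ and $Q$ fixed.
The cubic stays smooth, and $T$ moves in a flat family whose general member is smooth.

\begin{proof}[Proof of Theorem~\ref{thm:scroll}]
Suppose infinitely many hyperplane sections contain a cubic scroll.
By Lemma~\ref{lem:finite}, two of the hyperplanes, $H\neq H'$, satisfy $D(H)=D(H')$.
By Proposition~\ref{prop:meet}, $D(H)=D(\Lambda)$ for the $3$-plane $\Lambda=H\cap H'$.

Let $T\subseteq V\cap H$ be a cubic scroll, and put $\alpha=[T]-h^2$.
Then $\alpha\cdot h^2=0$ and $\alpha^2=7-6+3=4$.
The image of $\alpha$ in $\Prim(V)$ lies in $D(H)=D(\Lambda)$.
The cubic surface $Y=V\cap\Lambda$ has class $h^2$.
So by Proposition~\ref{prop:sections}(3), $\alpha$ is a $\Ql$-linear combination of the components of $Y$.
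In particular, $Y$ is reducible.

The surface $Y$ is also reduced.
Otherwise $F=u^2v+l_1Q_1+l_2Q_2$ with $u,v,l_1,l_2$ linear, and $V$ would be singular at the common zeros of $u,l_1,l_2,Q_1,Q_2$.
This leaves two cases.

\emph{Case 1: $Y$ is the union of a plane $\Pi$ and an irreducible quadric.}
Then $\alpha=a(3[\Pi]-h^2)$ for some $a\in\Ql$.
The number $\alpha\cdot\Pi=8a$ is an integer, so $a\in\QQ$.
But $4=\alpha^2=24a^2$, which is impossible.

\emph{Case 2: $Y$ is the union of three planes $\Pi_1,\Pi_2,\Pi_3$.}
Intersecting $\sum_j[\Pi_j]=h^2$ with each plane gives $\Pi_i\cdot\Pi_j=-1$ for $i\neq j$.
Write $\alpha=\sum_ia_i[\Pi_i]$, so that $\sum_ia_i=0$.
The integers $b_i=\alpha\cdot\Pi_i=4a_i$ satisfy $\sum_ib_i=0$ and $\sum_ib_i^2=4\alpha^2=16$.
The second equation forces $(b_1,b_2,b_3)$ to be a permutation of $(\pm4,0,0)$, contradicting the first.
\end{proof}

\appendix

\section{Moment calculations}\label{sec:moments}

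We prove Theorem~\ref{thm:moments}.
Throughout, $p$ is large in terms of $G$, so $V$ is smooth modulo $p$.
Put $n=m-2$, $b=b(G)$, and $\widetilde E_\cc=E_\cc(q)/q^{(m-3)/2}$.
Call a nonzero $\cc$ \emph{bad} if $D(H_\cc)\neq0$, and \emph{good} otherwise.

Proposition~\ref{prop:sections}(2) gives
\[
\dim D(H_\cc)=\dim H^n(V_\cc)-\dim H^n(\PP^{n-1}).
\]
So the bad vectors form the fibers of a constructible set over an open subscheme of $\operatorname{Spec}\ZZ$.
For large $p$, the bad locus over $\ol{\FF}_p$ therefore has the same dimension $b$ as over $\CC$ \cite[9.5.5]{EGA}.
By Theorem~\ref{thm:geometric}, $b\leq m/2$ for even $m$, and $b\leq(m-3)/2$ for odd $m$.
By Theorem~\ref{thm:ci}, there are $O(q^b)$ bad vectors in $\FF_q^m$, each with $\widetilde E_\cc\ll q^{1/2}$, while good vectors have $\widetilde E_\cc\ll1$.

\begin{proof}[Proof of Theorem~\ref{thm:moments}(1)]
The preceding bounds give $M_G(q,\sigma)\ll_{d,m,\sigma}q^m+q^{b+\sigma/2}$.
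So $e_G(\sigma)\leq\max(m,b+\sigma/2)$.
For the lower bounds, fix a large $p$.

Suppose $b\neq-\infty$, and choose $\Lambda\in\LL$ with $\dim\Lambda^\perp=b$.
By Lemma~\ref{lem:dirichlet}, there are infinitely many powers $q$ of $p$ such that $\Lambda$ is defined over $\FF_q$ and every eigenvalue of $\Fr_q$ on $\Prim(V)^\vee(-n)$ has real part $\geq q^{n/2}/2$.
For each nonzero $\cc\in\Lambda^\perp(\FF_q)$, the space $D(H_\cc)^\vee(-n)$ is a nonzero quotient of this one.
So \eqref{eq:count} gives $|\widetilde E_\cc|\gg q^{1/2}$ once $q$ is large.
Hence $M_G(q,\sigma)\gg q^{b+\sigma/2}$ along this sequence, and $e_G(\sigma)\geq b+\sigma/2$.

Next we use a variance calculation, as in \cite[Appendix~A]{Wan23}.
Choose $\cc$ uniformly in $\FF_q^m$.
The events $\cc\cdot\bm x=0$, for $[\bm x]\in V(\FF_q)$, are pairwise independent, each of probability $1/q$.
So, as $q\to\infty$,
\[
q^{-m}\sum_{\cc\in\FF_q^m}\widetilde E_\cc^{\,2}\geq q^{3-m}(q^{-1}-q^{-2})\,\#V(\FF_q)=1+o(1).
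\]
The zero vector contributes $O(q^{-1})$ to the left side, and the bad vectors contribute $O(q^{1-m/2})$.
Since $\widetilde E_\cc\ll1$ for good $\cc$, a positive proportion of all $\cc$ satisfy $|\widetilde E_\cc|\geq1/2$.
Thus $M_G(q,\sigma)\gg q^m$ for large $q$, and $e_G(\sigma)\geq m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:moments}(2)]
We split the sum $\sum_{\cc\neq\bm0}\widetilde E_\cc^{\,m}$ into three parts.

\emph{Smooth sections.}
Over the open set $\mcal U\subseteq\Aff^m$ where $V_\cc$ is smooth of dimension $m-3$, the groups $H^{m-3}(V_\cc)$ form a lisse sheaf $\mcal H$.
It is pure of weight $m-3$, has rank
\[
2g=\bigl((d-1)^{m-1}-(d-1)\bigr)/d,
\]
and carries an alternating perfect pairing with values in $\Ql(3-m)$.
Its Frobenius trace at $\cc$ is $-E_\cc(q)$.

A Lefschetz pencil of hyperplane sections exists over $\ol\QQ$, hence over $\ol{\FF}_p$ for large $p$.
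Its vanishing cycles span $H^{m-3}(V_\cc)$, because $H^{m-3}(V)=0$.
So the geometric monodromy group of $\mcal H$ is $\mathrm{Sp}_{2g}$, by \cite[Th\'eor\`eme~5.10]{Del74}.

Let $\mcal H_m=\mcal H^{\otimes m}(m(m-3)/2)$, whose Frobenius trace at $\cc$ is $\widetilde E_\cc^{\,m}$.
The $\mathrm{Sp}_{2g}$-invariants of $\mcal H_m$ are spanned by products of the pairing, so Frobenius acts trivially on them.
Their dimension is $1\cdot3\cdots(m-1)$ when $m\leq2g$.
This covers every case but $(d,m)=(3,4)$, where $2g=2$ and the dimension is $2$.
The Betti numbers $\dim H^i_c(\mcal U_{\ol{\FF}_p},\mcal H_m)$ are bounded independently of $p$, by constructibility over $\ZZ[1/\ell]$.
By the trace formula and \cite{Del80}, the smooth sections contribute $\kappa q^m+O_G(q^{m-1/2})$.

\emph{Good singular sections.}
There are $O_G(q^{m-1})$ such $\cc$, and each contributes $O(1)$.

\emph{Bad sections.}
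By Corollary~\ref{cor:count}, those with $\dim\Lambda_\cc>n/2$ contribute $O(q^{m/2-1}\cdot q^{m/2})$.
For the others, $\Lambda_\cc$ is an $\frac n2$-plane in $V$ defined over $\FF_q$.
Theorem~\ref{thm:ci}(2) then gives $E_\cc(q)=q^{n/2}+O(q^{(n-1)/2})$, so $\widetilde E_\cc^{\,m}=q^{m/2}(1+O(q^{-1/2}))$.
By Corollary~\ref{cor:count} again, each of the $N_G(q)=O(1)$ planes contributes $q^m+O(q^{m-1/2})$.
\end{proof}

\end{document}
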